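# Twistor families and the global Torelli theorem for all primitive symplectic varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Kähler class on a primitive symplectic variety defines a locally trivial twistor family, whatever the singularities. We deduce the global Torelli theorem and the surjectivity of the period map with no hypothesis on $b_2$ or on the singularities. The main step is a regularity theorem: near every point, the singular Ricci-flat metric has a potential whose full Hessian is uniformly close to the metric.

## 1. Introduction

A *primitive symplectic variety* is a normal compact Kähler variety $X$ with rational singularities and $H^1(X,\mathcal O_X)=0$, such that the holomorphic 2-forms on the regular locus $X^\circ$ are spanned by a symplectic form $\sigma$. This class contains all irreducible symplectic varieties.

We use the following foundations from Bakker–Lehn [BL2], which hold for every $b_2$. The lattice $\Lambda\cong H^2(X,\mathbb Z)/\mathrm{torsion}$ has a pure Hodge structure with $H^{2,0}=\mathbb C\sigma$. It carries a form $q$ of signature $(3,b_2-3)$ satisfying the Fujiki relation. Let $\mathfrak M$ be a connected component of the moduli space of $\Lambda$-marked primitive symplectic varieties, glued from locally trivial deformation spaces. The period map

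$$P:\mathfrak M\to\Omega_\Lambda=\{[x]\in\mathbb P(\Lambda_{\mathbb C}) : q(x)=0,\ q(x,\bar x)>0\}$$

is a local isomorphism. Identifying inseparable points gives a Hausdorff manifold $\overline{\mathfrak M}$ and a local isomorphism $\overline P:\overline{\mathfrak M}\to\Omega_\Lambda$. Inseparable points represent bimeromorphic varieties.

**Previous results.** For smooth $X$, the map $\overline P$ is surjective by Huybrechts [Hu1] and an isomorphism by Verbitsky [Ve]. Menet [Me] extended this to symplectic orbifolds. These proofs use twistor families, which were not available for general singularities.

Bakker and Lehn replaced twistor families by Ratner theory, which requires $b_2\ge5$. Under that hypothesis, [BL2, Theorem 1.1] shows that $\overline P$ is an isomorphism onto the complement of a countable set. It is then surjective if $X$ is $\mathbb Q$-factorial and terminal [BL2] or has a crepant resolution [BL1].

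Donten-Bury, Kapustka, Piroddi and Wawak [DKPW] constructed irreducible symplectic fourfolds with $b_2=4$ and non-quotient singularities, to which none of these theorems applies. Surjectivity for small $b_2$ is also raised in [Ph].

**New results.** Let $X$ be any primitive symplectic variety and $\kappa$ a Kähler class. The singular Ricci-flat metric $g$ in $\kappa$ is hyperkähler on $X^\circ$. Denote its complex structures by $I_t$, $t\in\mathbb P^1$.

**Theorem A.** *The twistor complex structure on $X^\circ\times\mathbb P^1$ extends to a normal complex space $\mathcal X$ with underlying topological space $X\times\mathbb P^1$. The projection $\mathcal X\to\mathbb P^1$ is a locally trivial family of primitive symplectic varieties, each with singular Ricci-flat metric $g$. Its period map is an isomorphism onto the conic $\Omega_\Lambda\cap\mathbb P(W_{\mathbb C})$, where $W=\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma,\kappa\rangle$.*

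**Theorem B.** *For every $\Lambda$ and every component $\mathfrak M$:*

1. *The map $\overline P:\overline{\mathfrak M}\to\Omega_\Lambda$ is an isomorphism. In particular $P$ is surjective, and points of $\mathfrak M$ with equal periods represent bimeromorphic varieties.*
2. *The monodromy group of $\mathfrak M$ has finite index in $O(\Lambda)$.*

In particular, global Torelli holds for the fourfolds of [DKPW]. Both theorems rest on the following estimate.

**Theorem C.** *Let $\omega$ be the Kähler form of $g$. For every $x\in X$ and $\epsilon>0$ there are $r>0$ and a Lipschitz function $u$ on $B(x,r)$ such that, on $B(x,r)\cap X^\circ$,*

$$i\partial\bar\partial u=\omega,\qquad |u-\tfrac12d(x,\cdot)^2|\le\epsilon r^2,\qquad|\nabla^2u-g|\le\epsilon .$$

By work of Namikawa–Odaka, Xu–Zhuang and Odaka (see [Od]), every symplectic germ carries some hyperkähler cone metric. Theorem C concerns the given metric $g$, and its proof does not use those results.

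**Method.** A hyperkähler cone is foliated by flat quotients of $\mathbb H\setminus0$. A closed $SU(2)$-invariant 2-form is harmonic along these four-dimensional leaves. In §3 this gives a decay estimate, and hence very accurate approximate Euler fields on $X$. In §4, a maximum principle along the approximate leaves proves Theorem C. In §5 we construct Lipschitz vector fields that trivialise the twistor family locally.

Three inputs come from recent preprints: the metric structure theorem of Guo–Song–Sturm [GSS], the singular Demailly–Păun criterion [Vu], and, only for Theorem B(2), a boundedness theorem from [FLTZ]. Each is stated where it is used.

## 2. Metric preliminaries

### 2.1. The metric

Let $\dim_{\mathbb C}X=2n$ and $m=4n$. By [EGZ, Pă], $\kappa$ contains a unique current $\omega$ with bounded local potentials that is a Ricci-flat Kähler metric $g$ on $X^\circ$. Holomorphic forms on $X^\circ$ are parallel [CGGN].

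Write $\operatorname{Re}\sigma=g(A\cdot,\cdot)$. Then $\sigma(A^2\cdot,\cdot)$ is a parallel $(2,0)$-form, so $A^2$ is a negative scalar. After scaling $\sigma$, we obtain a hyperkähler structure $I_1,I_2,I_3$. Its forms $\omega_a=g(I_a\cdot,\cdot)$ satisfy $\omega_1=\omega$ and $\omega_2+i\omega_3=\sigma$. Put $I_0=\mathrm{id}$ and $d^c_au=-\frac12du\circ I_a$, so that $dd^c_1=i\partial\bar\partial$.

We use two facts about $g$.

* **(R1)** The completion of $(X^\circ,g)$ is a noncollapsed $\mathrm{RCD}(0,m)$ space, naturally homeomorphic to $X$. The set $X\setminus X^\circ$ has Hausdorff dimension at most $m-4$.
* **(R2)** The volume densities at the points of $X\setminus X^\circ$ are bounded above by a constant less than $1$.

(R1) is [GSS, Corollaries 1.1 and 1.2]. (R2) is the density gap of Székelyhidi [Sz], adapted to Kähler spaces in the proof of [GSS, Corollary 1.1].

Unless stated otherwise, constants $c,C>0$ depend only on $(X,g)$.

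### 2.2. The regularity scale

A *model* is a rescaling $(X,r^{-2}g)$ with $r\le1$, or a pointed Gromov–Hausdorff limit of such rescalings. Models are uniformly noncollapsed $\mathrm{RCD}(0,m)$ spaces. We freely use Bishop–Gromov comparison, the Sobolev and Poincaré inequalities, volume convergence and volume-cone rigidity [DG]. We also use the gradient estimate for $\Delta u=\text{const}$, which follows from the harmonic case [Ji] after taking the product with $\mathbb R$.

For a model $Y$, let $Y^\circ$ be its set of points of density one, and write $B^\circ=B\cap Y^\circ$. Fix a smooth nonincreasing function $\chi$, constant on $[0,\frac12]$ and zero on $[1,\infty)$. Put

$$\vartheta(x,s)=s^{-m}\int_Y\chi(d(x,z)/s)\,dz,$$

with $\chi$ normalised so that $\vartheta\equiv1$ on $\mathbb R^m$. This is an average of volume ratios, so it is nonincreasing in $s$.

By (R2) and Anderson's theorem [An], there is $\epsilon_0>0$ with the following property. If $\vartheta(x,s)>1-2\epsilon_0$, then $B(x,cs)$ is smooth, with bounded geometry at scale $s$.

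Thus $Y^\circ$ is open and hyperkähler, and convergence of models is smooth on regular parts after passing to a subsequence. Density is continuous along the interior of a minimising geodesic [Den]. The density gap therefore makes $Y^\circ$ geodesically convex.

Fix a smooth nondecreasing $\varphi$, equal to $0$ below $1-\epsilon_0$ and to $1$ above $1-\epsilon_0/2$. Define

$$\varrho(x)=\int_0^\infty\varphi(\vartheta(x,s))\,ds .$$

On $\mathbb R^m$ this is infinite. On every other model it is finite, and the integrand passes from $1$ to $0$ within $c\varrho(x)\le s\le C\varrho(x)$. The ball $B(x,c\varrho(x))$ has bounded geometry at scale $\varrho(x)$. Since $|\nabla_x\vartheta|\le C/s$, the function $\varrho$ is $C$-Lipschitz. It vanishes exactly on $Y\setminus Y^\circ$.

For every $p<4$,

$$\operatorname{Vol}\big(B(x,r)\cap\{\varrho\le\tau r\}\big)\le C_p\tau^pr^m\qquad(0<\tau\le 1).\tag{2.1}$$

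This follows from quantitative stratification [CN, ABS], once we know that every conical model $\mathbb R^{m-3}\times Z'$ is Euclidean. To see this, note first that no model has boundary, by (R1) and [BNS]. The parallel vector fields on the regular part of such a cone form an $\mathbb H$-module of real dimension at least $m-3$. Hence its holonomy is trivial. This excludes products of $\mathbb R^{m-2}$ with a cone of angle less than $2\pi$. So $Z'$ is smooth away from its vertex. It is flat with trivial holonomy, so it is $\mathbb R^3$.

Mollifying $\varrho$ gives smooth cutoffs $\chi_\tau$, equal to $0$ on $\{\varrho\le\tau\}$ and to $1$ on $\{\varrho\ge4\tau\}$, with $|\nabla^j\chi_\tau|\le C\tau^{-j}$ for $j=1,2$. By (2.1), on bounded sets,

$$\|\nabla\chi_\tau\|_{L^p}\to0\quad(p<4),\qquad\|\Delta\chi_\tau\|_{L^p}\to0\quad(p<2).\tag{2.2}$$

In particular, the singular set has zero capacity.

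Suppose $w\ge0$ lies in $L^6(B)$ and satisfies $\Delta w\ge-Cw$ on $B^\circ$. Caccioppoli's inequality with $\chi_\tau$ shows that $w$ is a $W^{1,2}_{\rm loc}$ subsolution on $B$, so Moser's mean value inequality applies. For example, an $L^2$ holomorphic function or 1-form $\theta$ on $B^\circ$ is locally bounded on $B$, because $(1+|\theta|^2)^{1/6}$ is subharmonic.

Write $\|\cdot\|_r$ for the root mean square over $B(y,r)$. Call a 1-form $\alpha$ on $B(y,r)^\circ$ *harmonic* if it is locally bounded on $B(y,r)$ and $\nabla^*\nabla\alpha=0$. Since $\mathrm{Ric}=0$, this operator is also the Hodge Laplacian. The mean value inequality and interior estimates give

$$|\alpha|\le C\|\alpha\|_r,\qquad|\nabla\alpha|\le C(r^{-1}+\varrho^{-1})\|\alpha\|_r\qquad\text{on }B(y,3r/4)^\circ .\tag{2.3}$$

The next lemma is the reason for this definition of $\varrho$.

**Lemma 2.1.** *There is a constant $L\ge1$ with the following property. Let $0<\varrho(x)<\infty$, let $B=B(x,L\varrho(x))$, and let $V$ be a bounded smooth vector field on $B^\circ$. Suppose that, for some $b\in\mathbb R$, the tensor $S=\operatorname{Sym}\nabla V-bg$ satisfies $|S|\le\epsilon\varrho(x)/\varrho$ on $B^\circ$. Then $|V\log\varrho-b|\le C\epsilon$ at $x$.*

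*Proof.* Only scales $s$ comparable to $\varrho(x)$ matter. Choose $L$ so that $B$ contains $B(x,2s)$ for all of them. For almost every $z$ there is a unique minimising geodesic $\ell_z\subset Y^\circ$ from $x$ to $z$, and $d$ is differentiable in each variable at $(x,z)$.

Differentiate $\vartheta$ under the integral sign. Add the identity $\int\operatorname{div}_z(\chi(d/s)V)\,dz=0$, which holds by (2.2). The first variation formula gives

$$V\vartheta=s^{-m}\int\Big[s^{-1}\chi'(d/s)\Big(b\,d+\int_{\ell_z}S(\dot\ell_z,\dot\ell_z)\Big)+\chi(d/s)\,(bm+\operatorname{tr}S)\Big]dz .$$

The terms containing $b$ sum to $-bs\,\partial_s\vartheta$. By Bishop's inequality in polar coordinates, the remaining terms are bounded by

$$Cs^{-1}\int_B|S|\,d(x,z)^{1-m}dz\le C\epsilon .$$

Here we used $\varrho\ge\varrho(x)/2$ on $B(x,c\varrho(x))$, and (2.1) elsewhere. Multiply by $\varphi'(\vartheta)$ and integrate in $s$. Since $-\int s\,\partial_s[\varphi(\vartheta)]\,ds=\varrho$, the lemma follows. ∎

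### 2.3. Primitives and invariant forms

**Lemma 2.2.** *Each point of $X$ has a Stein neighbourhood $U$ with bounded coclosed 1-forms $\beta_a$ on $U^\circ$ satisfying $d\beta_a=\omega_a$. One may take $\beta_1=d^c_1\phi$ with $\phi$ Lipschitz.*

*Proof.* A bounded potential $\phi$ of $\omega_1$ has constant Laplacian, so it is locally Lipschitz. Any form $d^c_a\phi$ is coclosed.

Let $\pi$ be a resolution of $X$. The form $\pi^*\sigma$ extends holomorphically, and its class comes from $H^2(X,\mathbb C)$. So $\pi^*\sigma=d\theta$ over a small Stein set $U$. Since $H^1(\pi^{-1}U,\mathcal O)=0$, we can subtract an exact form to make $\theta$ of type $(1,0)$. It is then holomorphic, and hence coclosed on $U^\circ$.

The measure $i\theta\wedge\bar\theta\wedge\pi^*\omega^{2n-1}$ is locally finite because $\omega$ has bounded potentials. Thus $\theta$ is locally $L^2$, and so locally bounded. Put $\beta_2+i\beta_3=\theta$ and shrink $U$. ∎

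The forms $\beta_a$ are harmonic. Cover $X$ by finitely many such sets $U$. Scale $g$ once so that each unit ball $B(y,1)$ lies in one of them, and choose one for each $y$.

Call a 2-form *invariant* if it has type $(1,1)$ for $I_1,I_2,I_3$. Such a form is primitive, so a closed invariant form is also coclosed.

**Lemma 2.3.** *Let $\eta$ be a closed invariant form, let $\xi$ be a tangent vector, and put $\xi_a=I_a\xi$ for $0\le a\le3$.*

1. *If $R$ is the curvature, then $\big|\sum_a\nabla^2_{\xi_a,\xi_a}\eta\big|\le C|\xi|\,|R(\xi,\cdot)|\,|\eta|$.*
2. *If $\nabla_{\xi_a}\eta=0$ for all $a$, then $(\nabla_V\eta)(\xi_a,\cdot)=0$ for all $a$ and all $V$.*

*Proof.* All covariant derivatives of $\eta$ are invariant. For $V,v,W$ of type $(1,0)$ for $I_1$, closedness gives

$$(\nabla_v\eta)(V,\bar W)=(\nabla_V\eta)(v,\bar W).\tag{2.4}$$

Put $v_1=\xi_0-i\xi_1$ and $v_2=\xi_2-i\xi_3$. Then $I_2v_1=\bar v_2$, so $\sum_j\eta'(v_j,\bar v_j)=0$ for every invariant form $\eta'$. By (2.4) and its conjugate,

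$$(\nabla^2_{\bar v_j,v_j}\eta)(V,\bar W)=(\nabla^2_{\bar v_j,V}\eta)(v_j,\bar W)=(\nabla^2_{V,\bar W}\eta)(v_j,\bar v_j)+(R(\bar v_j,V)\eta)(v_j,\bar W).$$

The first term on the right sums to zero over $j$. Also $\operatorname{Re}\sum_j\nabla^2_{\bar v_j,v_j}=\sum_a\nabla^2_{\xi_a,\xi_a}$ and $|R(\xi_a,\cdot)|=|R(\xi,\cdot)|$. This proves (1).

For (2), equation (2.4) gives $(\nabla_V\eta)(v_j,\cdot)=0$ for $V$ of type $(1,0)$. Invariance under $I_2$ gives the same for $\bar v_j$. Conjugation handles $V$ of type $(0,1)$. ∎

## 3. Approximate Euler fields

### 3.1. Conical scales

Call $(y,r)$ *$\delta$-conical* if $r\le\delta$ and $\vartheta(y,\delta r)-\vartheta(y,r/\delta)\le\delta$. Monotonicity gives:

> **(★)** For each $y$, the scales $r\le1$ that are not $\delta$-conical lie in at most $C(\delta)$ intervals of the form $[s,2s]$.

A *conical sequence* is a sequence of $\delta_i$-conical pairs $(y_i,r_i)$ with $\delta_i\to0$. We always rescale it so that $r_i=1$, multiplying potentials and primitives by the same factor as $g$.

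A subsequence converges to a metric cone $Z$ with vertex $o=\lim y_i$. On $Z$ write

$$|x|=d(o,x),\qquad \xi=\nabla(|x|^2/2),\qquad \Upsilon=1+|x|/\varrho .$$

On $Z^\circ$ we have $\nabla\xi=\mathrm{id}$ and $R(\xi,\cdot)=0$. The function $\Upsilon$ is invariant under the dilations $\mathsf d_s$. By (2.1), $\|\Upsilon\|_r\le C$ for all $r$.

For a 1-form on $B(y,r)^\circ$, define the scale-invariant seminorm

$$G(\alpha;r)=r^{-1}\inf_{v\in W^{1,2}(B(y,r))}\|\alpha-dv\|_r .$$

If $\alpha$ is bounded, harmonic and coclosed, the infimum may be taken over harmonic $v$. Indeed, harmonic replacement of $v$ does not increase the norm. For such $v$, the form $\alpha-dv$ is again harmonic.

On a ball about $o$, a bounded harmonic 1-form satisfies the radial homotopy formula

$$\alpha=dv+\mathsf K\,d\alpha,\qquad v=\int_0^1\mathsf d_s^*(\iota_\xi\alpha)\frac{ds}s,\qquad\mathsf K\eta=\int_0^1\mathsf d_s^*(\iota_\xi\eta)\frac{ds}s .\tag{3.1}$$

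The integrals converge by (2.3). On smaller balls, $v$ is bounded and $dv\in L^2$.

Suppose uniformly bounded harmonic forms $\alpha_i$ on $B(y_i,R)^\circ$ converge to $\alpha$ on $B(o,R)^\circ$. Transplanting $\chi_\tau v$ to $X$ and letting $\tau\to0$ gives

$$\limsup_iG(\alpha_i;\lambda)\le\lambda^{-1}\|\mathsf K\,d\alpha\|_\lambda\qquad(\lambda<R).\tag{3.2}$$

**Lemma 3.1.** *We have $G(\beta_a;r)\le C$ for all $y$ and all $r\le1$.*

*Proof.* Abbreviate this quantity to $G(r)$. Always $G(r')\le CG(r)$ for $r/4\le r'\le r$.

We claim that there are $\delta$ and $A$ such that $G(r/4)\le\frac12G(r)+A$ at all $\delta$-conical scales. Otherwise there is a conical sequence with $G(r_i)\to\infty$ and $G(r_i/4)>\frac12G(r_i)$. Choose nearly minimising harmonic functions $v_i$. By (2.3), the rescaled forms $(\beta_a-dv_i)/G(r_i)$ subconverge on $B(o,3/4)^\circ$. The limit is closed, which contradicts (3.2).

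Now iterate over $r=4^{-j}$ and use (★). ∎

Let $\mathcal P_r$ be the space of real Lipschitz functions $u$ on $B(y,r)$, modulo constants, with $dd^c_1u=c(u)\omega_1$ on the regular part for some constant $c(u)$. For such $u$ and $a=2,3$, put

$$h=\nabla^2u-c(u)g,\qquad\zeta_a=dd^c_au-c(u)\omega_a=\tfrac12\big(h(I_a\cdot,\cdot)-h(\cdot,I_a\cdot)\big).$$

The equation for $u$ says that $h(I_1\cdot,I_1\cdot)=-h$. It follows that the closed forms $\zeta_2,\zeta_3$ are invariant, and that

$$h=\zeta_2(\cdot,I_2\cdot)+\zeta_3(\cdot,I_3\cdot).\tag{3.3}$$

Define a seminorm and a norm on $\mathcal P_r$, both scale-invariant:

$$E(u;r)=\sum_{a=2,3}G(d^c_au-c(u)\beta_a;r),\qquad N(u;r)=|c(u)|+r^{-1}\|\nabla u\|_{r/4}.$$

By (2.3),

$$|h|\le CE(u;r)(1+r/\varrho)\quad\text{on }B(y,3r/4)^\circ.\tag{3.4}$$

**Lemma 3.2.** *Let a conical sequence converge to $Z$. After passing to a subsequence, the following hold.*

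1. *There are uniformly Lipschitz functions $u_i$ on $B(y_i,2)$ with $dd^c_1u_i=\omega_1$. They converge uniformly to $|x|^2/2$, and $E(u_i;1)\to0$.*
2. *Every $I_1$-holomorphic function $f$ on $Z^\circ$ with $f=O(|x|^2)$ is a limit of uniformly Lipschitz holomorphic functions $f_i$ on $B(y_i,2)$.*

*Proof.* We use the peak section method of Donaldson–Sun [DS]. We may assume that the chart $U$ is fixed. Give the trivial line bundle on $U^\circ$ the metric $e^{-\phi}$, where $\phi$ is the rescaled potential. In a unitary frame its connection is $d-i\beta_1$.

By Lemma 3.1, on each fixed ball, suitable gauge transforms of $\beta_1$ subconverge to a bounded harmonic primitive of $\omega_1$. By (3.1), this primitive differs from $\mathsf K\omega_1=d^c_1(|x|^2/2)$ by an exact form. So on compact subsets of $Z^\circ$, the bundles with connection converge to the trivial bundle with metric $e^{-|x|^2/2}$.

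Cut off the sections $1$ and $f$, using $\chi_\tau$ and a radial cutoff far from $o$, and transplant them to $U^\circ$. By (2.2) and the Gaussian decay, a diagonal choice makes their $\bar\partial$ tend to zero in $L^2$.

The manifold $U^\circ$ admits a complete Kähler metric, and $\omega_1$ is Ricci-flat. So the $L^2$ estimate [Dem, VIII.6.1] applies with a uniform constant. It gives holomorphic sections $s_i,s_i'$, bounded in $L^2$, that converge on $Z^\circ$ to $1$ and $f$.

For a holomorphic section $s$, both $w=|s|$ and $w=|\nabla s|$ are locally bounded on $U$ and satisfy $\Delta w\ge-Cw$ on $U^\circ$ [DS, §2]. Moser iteration bounds them uniformly on fixed balls. Hence $|s_i|^2\to e^{-|x|^2/2}$ uniformly on fixed balls.

Take $u_i=-\log|s_i|^2$ and $f_i=s_i'/s_i$. By Lemma 3.1, gauge transforms of $d^c_au_i-\beta_a$ are uniformly bounded and subconverge to closed forms. So $E(u_i;1)\to0$ by (3.2). ∎

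### 3.2. Decay

**Lemma 3.3.** *There is $C_1$ such that, for every $\lambda\in(0,\frac14)$, the following holds if $\delta$ is small enough. For every $\delta$-conical $(y,r)$ and every $u\in\mathcal P_r$, there is $u'\in\mathcal P_r$ with*

$$N(u';\lambda r)\le C_1E(u;r),\qquad E(u-u';\lambda r)\le C_1\lambda E(u;r).$$

*Proof.* If $E(u;r)=0$, take $u'=0$. Otherwise argue by contradiction. It suffices to take a conical sequence and functions $u_i$ with $E(u_i;1)=1$, and to construct $u_i'$ along a subsequence.

Choose harmonic gauge transforms of $d^c_au_i-c(u_i)\beta_a$ with norm at most $2$. They subconverge on $B(o,3/4)^\circ$ to harmonic forms $\alpha_a$ with $|\alpha_a|\le C$. The forms $\zeta_a=d\alpha_a$ are invariant. They are related as in (3.3) to the limit $h$ of the tensors $h_i$. They satisfy $|\zeta_a|\le C\Upsilon/|x|$ for $|x|\le\frac12$.

*The leaves.* The fields $\xi_a=I_a\xi$ satisfy $\nabla\xi_a=I_a$ and $\xi_a\log|x|=\delta_{a0}$. If $Z\ne\mathbb R^m$, Lemma 2.1 also gives $\xi_a\log\varrho=\delta_{a0}$. In either case these fields are complete on $Z^\circ\setminus\{o\}$ and preserve $\Upsilon$.

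They have the same brackets as the corresponding fields on $\mathbb H$, so they integrate to an action of the simply connected group $\mathbb H^*$. The orbit map through a point with $|x|=1$ is a totally geodesic isometric immersion of $\mathbb R^4\setminus0$. The tangent bundle of $Z^\circ$ is flat along it, because $R(\xi_a,\cdot)=0$.

*Expansion at the vertex.* By Lemma 2.3(1), the components of $\zeta_a$ in a parallel frame are harmonic functions on a punctured ball in $\mathbb R^4$. They are $O(|x|^{-1})$, so they extend over the origin.

Let $\zeta_a^0$ be the form that is parallel on each leaf and has this value at the origin. Interior estimates in $\mathbb R^4$ give

$$|\zeta_a^0|\le C\Upsilon,\qquad|\zeta_a-\zeta_a^0|\le C\Upsilon|x|\qquad(|x|\le\tfrac14).\tag{3.5}$$

Thus $\zeta^0_a$ is the locally uniform limit of $s^{-2}\mathsf d_s^*\zeta_a$ as $s\to0$. It is therefore smooth, closed and invariant. Let $h^0$ be the corresponding limit of $h$.

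*The leading term is a Hessian.* Lemma 2.3(2) and (3.3) give $(\nabla h^0)(\xi_a,\cdot)=0$. Put

$$f=\tfrac12\big(h^0(\xi,\xi)-ih^0(\xi,I_1\xi)\big).$$

Then $df=h^0(\xi,\cdot)-ih^0(\xi,I_1\cdot)$. So $f$ is holomorphic and $\nabla^2\operatorname{Re}f=h^0$. It is homogeneous of degree two. By (3.5) it is locally $L^2$, and hence locally bounded.

Take $f_i$ from Lemma 3.2 and put $u_i'=\operatorname{Re}f_i$. Since $|df|\le C\Upsilon|x|$, we have $\limsup N(u_i';\lambda)\le C$. By (3.2) and (3.5),

$$\limsup_iE(u_i-u_i';\lambda)\le\sum_a\lambda^{-1}\|\mathsf K(\zeta_a-\zeta_a^0)\|_\lambda\le C\lambda .$$

These constants do not depend on $\lambda$ or on $Z$. ∎

We need a potential that has very small $E$ and whose gradient is also controlled. To obtain both, we iterate Lemma 3.3 on whole subspaces of $\mathcal P_r$.

**Proposition 3.4.** *There are $\gamma_0\in(0,1)$ and $T_0$ with the following property. For $y\in X$, $T\ge T_0$ and $0<s\le1/T$, there are $D\in[T^{\gamma_0},T]$ and $u\in\mathcal P_{Ds}$ with*

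$$c(u)=1,\qquad N(u;Ds)\le8,\qquad E(u;Ds)\le D^{-6}.$$

*Proof.* Call a subspace $\mathcal V\subset\mathcal P_r$ *$\epsilon$-good* if $E(\cdot\,;r)\le\epsilon N(\cdot\,;r)$ on it.

Apply the Poincaré inequality to $|\nabla u|$ on dyadic balls, using (3.4) and (2.1). This gives

$$N(u;r)\le C_0N(u;\lambda r)+C(\lambda)E(u;r),\tag{3.6}$$

with $C_0$ independent of $\lambda$. Fix $\lambda<\frac14$ with $4(m+1)C_0C_1\lambda\le1$. Then choose $\epsilon_1\le\frac18$, and finally $\delta$, small enough for the following three claims.

*(i) An $\epsilon_1$-good space has dimension at most $m+1$.*

Otherwise it contains $u_1,\dots,u_{m+1}$ with $c(u_j)=0$ and with $r^{-1}\nabla u_j$ orthonormal for $\|\cdot\|_{r/4}$. By the Poincaré inequality, the functions $r^{-2}\langle\nabla u_j,\nabla u_k\rangle$ are within $C\epsilon_1$ of $\delta_{jk}$ in mean. So these $m+1$ gradients are independent at some regular point, which is impossible.

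*(ii) Suppose $r$ is $\delta$-conical and $\mathcal V\subset\mathcal P_r$ is $\epsilon$-good, with $\epsilon\le\epsilon_1$. Then $\mathcal P_{\lambda r}$ contains an $\epsilon/2$-good space of the same dimension.*

Choose a basis $u_j$ of $(\mathcal V,N)$ consisting of unit vectors whose dual functionals have norm one (an Auerbach basis). Define a linear map by $\mathsf Tu_j=u_j-u_j'$, using Lemma 3.3. Then

$$E(\mathsf Tu;\lambda r)\le(m+1)C_1\lambda\epsilon\,N(u;r).$$

By (3.6), for $\epsilon_1$ small,

$$N(\mathsf Tu;\lambda r)\ge N(u;\lambda r)-(m+1)C_1\epsilon N(u;r)\ge N(u;r)/(2C_0).$$

So $\mathsf T\mathcal V$ is the required space.

*(iii) Suppose $r$ is $\delta$-conical, $\mathcal V\subset\mathcal P_r$ is $\epsilon_1/10$-good, and no $u\in\mathcal V$ has $c(u)=1$ and $N(u)\le8$. Then $\mathcal V$ lies in a strictly larger $\epsilon_1$-good space.*

By Lemma 3.2(1), for $\delta$ small there is $u_0\in\mathcal P_r$ with $c(u_0)=1$, $N(u_0)\le2$ and $E(u_0)\le\epsilon_1/10$. Let $u\in\mathcal V$, so that $|c(u)|\le N(u)/8$.

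If $N(u)\le4$, then $N(u+u_0)\ge|1+c(u)|\ge\frac12$. If $N(u)\ge4$, then $N(u+u_0)\ge N(u)/2$. In both cases $N(u+u_0)\ge(N(u)+1)/10$. Hence $\mathcal V\oplus\mathbb Ru_0$ is $\epsilon_1$-good.

*Choice of scales.* Consider the scales $s\lambda^{-k}$ with $0\le k\le k_*=\lfloor\log T/\log\lambda^{-1}\rfloor$. Fix an integer $M\ge2$ with $2^{1-M}\le\lambda^6$. For an integer $J$, put

$$k_j=M^j\lfloor k_*M^{-J}\rfloor\qquad(0\le j\le J).$$

By (★), we can fix $J$, independently of $y,s,T$, so that some $m+2$ consecutive blocks $[k_j,k_{j+1}]$ consist entirely of $\delta$-conical scales.

Descending one such block takes $(M-1)k_j$ steps. By (ii), this turns an $\epsilon_1$-good space into an $\epsilon_1D^{-6}$-good space at scale $Ds$, where $D=\lambda^{-k_j}$. For large $T$ we have $T^{\gamma_0}\le D\le T$ with $\gamma_0=M^{-J}/2$, and $D^{-6}\le\frac1{10}$.

Start with $\mathcal V=0$ at the top of these blocks. Alternately enlarge the space by (iii) and descend one block. By (i), enlargement must fail at the bottom of some block. The space obtained there contains the required $u$. ∎

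## 4. A maximum principle for invariant forms

**Theorem 4.1.** *Let $0<R\le1$, and let $\eta$ be a closed invariant form on $B(x_0,2R)^\circ\subset X$ with $|\eta|\le1+R/\varrho$. Then $|\eta|\le C$ on $B(x_0,R/2)^\circ$.*

*Proof.* Put $\gamma=\gamma_0/24$ and $\psi=(1-d(x_0,\cdot)/R)_+$. For $\nu>0$ define

$$\Psi(t)=2-\min(t,1)^\gamma+\nu t^{-3/2},\qquad Q=\frac{\psi^2|\eta|}{\Psi(\varrho/R)}.$$

It suffices to bound $Q$ independently of $\nu$, and then let $\nu\to0$.

The function $Q$ tends to zero at the singular set, so it has a maximum at a regular point $y$. Put $t=\varrho(y)/R$. Since $Q(y)\le1+1/t$, it is enough to derive a contradiction when $Q(y)\ge2$ and $t$ is below a fixed small constant. In that case $\psi(y)^2\ge t$.

*Normalisation.* Apply Proposition 3.4 with $s=\varrho(y)$ and $T=t^{-1/12}$. It gives $u$ and $D$ with

$$t^{-2\gamma}\le D\le t^{-1/12}.$$

Rescale so that $\varrho(y)=1$. Put $\xi=\nabla u$ and $\xi_a=I_a\xi$, so that $\nabla\xi=\mathrm{id}+h$. By (2.3) and (3.4),

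$$|\xi|\le CD,\qquad|h|\le CD^{-5}/\varrho\qquad\text{on }B(y,3L)^\circ.\tag{4.1}$$

The forms $\zeta_a$ are closed and coclosed, so $|\nabla h|\le CD^{-5}$ on $B(y,c)$. Commuting derivatives of $\xi$ gives $|R(\xi,\cdot)|\le CD^{-5}$ there, where $R(\cdot,\cdot)$ is the curvature.

Put $w=|\eta|/|\eta(y)|$ and $\Phi(\tau)=\Psi(te^\tau)/\Psi(t)$. Maximality of $Q(y)$ says that

$$w\le\Phi(\log\varrho)\,\psi(y)^2/\psi^2,\quad\text{with equality at }y.\tag{4.2}$$

Near $0$, the function $\Phi$ and its first three derivatives are bounded independently of $\nu$. Moreover,

$$\Phi''(0)+2\Phi'(0)=-\frac{(\gamma^2+2\gamma)t^\gamma+\frac34\nu t^{-3/2}}{\Psi(t)}\le-\gamma t^\gamma.\tag{4.3}$$

On $B(y,c)$, the function $\log\psi$ is $Ct^{1/2}$-Lipschitz. So (4.2) gives $w\le C$ there. Elliptic estimates for $\eta$ then bound three derivatives of $w$ on a smaller ball of fixed radius.

*A difference operator.* Let $k=D^{-4}$, and let $y_a^\pm$ be the image of $y$ under the flow of $\xi_a$ for time $\pm k$. These points lie within distance $CD^{-3}$ of $y$. Put

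$$\mathcal L=k^{-2}\sum_{a=0}^3\sum_\pm(1\pm k\delta_{a0})\big(w(y_a^\pm)-w(y)\big).$$

*Lower bound.* Taylor's formula gives

$$\mathcal L=\sum_a\xi_a(\xi_aw)(y)+2\xi w(y)+O(kD^3).$$

We have $\sum_a\nabla_{\xi_a}\xi_a=-2\xi+O(D^{-4})$. Therefore

$$\mathcal L=\sum_a\nabla^2w(\xi_a,\xi_a)(y)+O(D^{-1}).$$

For any vector $V$, $\nabla^2_{V,V}|\eta|\ge\langle\nabla^2_{V,V}\eta,\eta\rangle/|\eta|$. Lemma 2.3(1) now gives $\mathcal L\ge-CD^{-1}$.

*Upper bound.* By (4.1) and Lemma 2.1,

$$\log\varrho(y_a^\pm)=\pm k\delta_{a0}+O(kD^{-5}).$$

Also $\log\psi(y_a^\pm)-\log\psi(y)=O(kDt^{1/2})=O(kD^{-5})$. The coefficients $1\pm k\delta_{a0}$ are positive, so (4.2) and (4.3) give

$$\mathcal L\le\Phi''(0)+2\Phi'(0)+C(k+k^{-1}D^{-5})\le-\gamma t^\gamma+CD^{-1}.$$

The two bounds give $\gamma t^\gamma\le CD^{-1}\le Ct^{2\gamma}$. This is false for small $t$. ∎

**Proof of Theorem C.** For fixed $x$ and any $r_i\to0$, the pairs $(x,r_i)$ form a conical sequence. Take $u_i$ from Lemma 3.2(1). By (3.4), Theorem 4.1 applies with $R=r_i/4$ to suitable multiples of $\zeta_2$ and $\zeta_3$. By (3.3),

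$$|\nabla^2u_i-g|\le CE(u_i;r_i)\to0\quad\text{on }B(x,r_i/8)^\circ .$$

The estimate for $u_i-\frac12d(x,\cdot)^2$ is part of Lemma 3.2. ∎

## 5. The twistor family

Let $\mathcal X^\circ=X^\circ\times\mathbb P^1$ carry its twistor complex structure [HKLR]. Fix $(x,t_0)\in X\times\mathbb P^1$. Rotate the triples $(I_a)$ and $(\beta_a)$ so that $I_1$ is the complex structure over $t_0$.

We do not yet know that $(X,I_1)$ is a complex space. We will use only §2.2, the bounded coclosed primitives $\beta_a$, Theorem 4.1 and the two inequalities in Theorem C. All of these are unaffected by the rotation.

Choose a coordinate $t$ centred at $t_0$ in which the holomorphic symplectic form for $I_t$ is

$$\sigma_t=(\omega_2+i\omega_3)+2t\omega_1-t^2(\omega_2-i\omega_3).$$

Over $|t|<1$, use the Hermitian metric $g+|dt|^2$. Its torsion is bounded. The curvature of the canonical bundle is also bounded, because the norm of the holomorphic volume form $\sigma_t^n\wedge dt$ depends only on $t$.

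### 5.1. Solving $\bar\partial$

**Lemma 5.1.** *Let $f$ be an $L^2$ form of type $(0,*)$ on $\mathcal X^\circ$, supported over a compact subset of $\{|t|<1\}$. Suppose $(\bar\partial+\bar\partial^*)f\in L^2$ in the sense of distributions on $\mathcal X^\circ$. Then $f$ is a $W^{1,2}$-limit of smooth forms with compact support in $\mathcal X^\circ$.*

*Proof.* The bundles $\Lambda^{0,*}$ for the structures $I_t\oplus i$ are irreducible Clifford modules for one Riemannian metric. The group $Sp(n)$ has no nontrivial characters, so Schur's lemma identifies them by Clifford-linear isometries that are parallel along $X^\circ$ and smooth in $t$.

Embed the disc in a flat torus $\mathbb T$. Under this identification, $\sqrt2(\bar\partial+\bar\partial^*)$ has the same symbol as the Dirac operator $\mathcal D$ of the Ricci-flat Kähler product $X^\circ\times\mathbb T$. Their difference has order zero and is parallel along $X^\circ$, so it is bounded.

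Since $\mathcal D^2=\nabla^*\nabla$, the domain of $\mathcal D_{\min}$ is $W^{1,2}_0$. It therefore suffices to prove $\mathcal D_{\max}=\mathcal D_{\min}$.

Let $s\in\ker\mathcal D_{\max}$. As in [HS], we combine cutoffs with a refined Kato inequality, here $|\nabla|s||^2\le\frac{m+1}{m+2}|\nabla s|^2$. For $\frac m{m+1}<p<1$, it shows that $w=(1+|s|^2)^{p/2}$ satisfies

$$\Delta w\ge c(1+|s|^2)^{p/2-1}|\nabla s|^2 .$$

Since $w\in L^{2/p}$ and $2/p>2$, (2.2) gives $\int\chi_\tau\Delta w=\int w\,\Delta\chi_\tau\to0$. So $s$ is parallel, and it lies in $W_0^{1,2}$ by (2.2). Thus $\ker\mathcal D_{\max}=\ker\mathcal D_{\min}$.

The embedding $W_0^{1,2}\subset L^2$ is compact, by Rellich's theorem on compact subsets and the Sobolev inequality for the pointwise norm. So the range of $\mathcal D_{\min}$ is closed. It equals $(\ker\mathcal D_{\max})^\perp=(\ker\mathcal D_{\min})^\perp$, which contains the range of $\mathcal D_{\max}$. The two operators have the same kernel and range, so they coincide. ∎

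Take $u$ and $r$ from Theorem C with $\epsilon=\frac1{10}$. The complex Hessian of $u$ on $\mathcal X^\circ$ is uniformly positive along the fibres. Its other components are $O(|du|)$. Hence $\Xi=u+A|t|^2$ is uniformly strictly plurisubharmonic over $|t|<1$ when $A$ is large. The set

$$\mathcal U=\{\Xi<r^2/4\}$$

is then a relatively compact neighbourhood of $(x,0)$ in $B(x,r)\times\{|t|<1\}$.

**Lemma 5.2.** *Every bounded smooth $\bar\partial$-closed $(0,1)$-form on $\mathcal U^\circ$ equals $\bar\partial F$ for a function $F\in W^{1,2}_{\rm loc}(\mathcal U)$ that is smooth on $\mathcal U^\circ$.*

*Proof.* We use Hörmander's three weights [Hö, §§4.1–4.2], taking all cutoffs and weights to be functions of $\Xi$. Choose cutoffs $\eta_j$ exhausting $\mathcal U$, and $\psi$ with $|d\eta_j|^2\le e^\psi$ for all $j$. Let $\mathsf T,\mathsf S$ be the maximal $\bar\partial$ operators on $\mathcal U^\circ$ in the complex

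$$L^2(e^{-\Phi+2\psi})\to L^2_{0,1}(e^{-\Phi+\psi})\to L^2_{0,2}(e^{-\Phi}).$$

For $f\in\operatorname{Dom}\mathsf T^*\cap\operatorname{Dom}\mathsf S$, the forms $\eta_jf$ converge to $f$ in graph norm. Lemma 5.1 applies to each $\eta_jf$. Hence $C_c^\infty(\mathcal U^\circ)$ is dense in this graph norm.

For such test forms, use the Hermitian Bochner–Kodaira–Nakano inequality [Dem, VII]. The torsion and canonical curvature terms are bounded, and $|d\psi|$ is bounded by a function of $\Xi$. So a sufficiently rapidly increasing convex function $\Phi$ of $\Xi$ gives

$$\|f\|^2\le\|\mathsf T^*f\|^2+\|\mathsf Sf\|^2 .$$

We can also arrange that the given form has finite weighted norm. By density and the Hahn–Banach theorem there is a solution $F\in L^2_{\rm loc}(\mathcal U)$. It is smooth on $\mathcal U^\circ$ by ellipticity. Lemma 5.1 applied to $\eta_jF$ gives $F\in W^{1,2}_{\rm loc}(\mathcal U)$. ∎

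### 5.2. Local triviality

**Proposition 5.3.** *There are a neighbourhood $B$ of $x$, a disc $\mathbb D$ about $t_0$, and an open embedding $H:B\times\mathbb D\to X\times\mathbb D$ over $\mathbb D$ with the following properties. The map $H$ is the identity over $t_0$. It preserves regular and singular loci. It is holomorphic from $(B^\circ,I_{t_0})\times\mathbb D$ to $\mathcal X^\circ$.*

*Proof.* We use Moser's method. Constants here may depend on $(x,t_0)$.

The form $\dot\sigma_t=\partial_t\sigma_t$ is parallel along $X^\circ$ and has no $(0,2)$-part for $I_t$. It has the bounded coclosed primitive

$$\mu_t=2\beta_1-2t(\beta_2-i\beta_3).$$

On $\mathcal U^\circ$, the form $d\mu=\dot\sigma_t+dt\wedge\dot\mu$ has no $(0,2)$-part. Lemma 5.2 therefore gives $F$ with $\bar\partial F=\mu^{0,1}$.

In particular $F_t=F(\cdot,t)$ is holomorphic in $t$. So it is bounded in $W^{1,2}$ near $x$, uniformly for small $t$. The form

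$$\theta_t=\mu_t-d_XF_t$$

has type $(1,0)$ for $I_t$ and satisfies $d_X\theta_t=\dot\sigma_t$.

*The form $\theta_t$ is bounded.* By the Kähler identities, $d^*\theta_t$ is a constant multiple of the trace of $\dot\sigma_t$. So $\Delta F_t$ is constant on the regular part, and hence weakly across the singular set. The gradient estimate bounds $\theta_t$ near $x$, uniformly in $t$. This form is harmonic, so $|\nabla\theta_t|\le C(1+1/\varrho)$.

*Its derivative is bounded.* Since $\theta_t$ has type $(1,0)$ and $d\theta_t$ is parallel, we can write

$$\nabla\theta_t=(\text{parallel tensor})+b_t,$$

with $b_t$ symmetric of type $(2,0)$. Let $J$ be a member of the twistor sphere that anticommutes with $I_t$. The form

$$\eta_t=b_t(\cdot,J\cdot)-b_t(J\cdot,\cdot)$$

is invariant, and its norm is a fixed positive multiple of $|b_t|$. It differs from $d(\theta_t\circ J)$ by a parallel form, so it is closed. Theorem 4.1, applied to its real and imaginary parts, gives $|\nabla\theta_t|\le C$ near $x$, uniformly in $t$.

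*The vector field.* The form $\Sigma=\sigma_t+dt\wedge\theta_t$ is closed and of type $(2,0)$, so it is holomorphic. Its kernel is spanned by $\widetilde V=\partial_t+V_t$, where $V_t$ is the $(1,0)$-field with $\iota_{V_t}\sigma_t=-\theta_t$. Thus $\widetilde V$ is holomorphic, and $|V_t|+|\nabla V_t|\le C$.

*The flow.* Along the flow of $\widetilde V$, the derivative of $\log\varrho$ is bounded. This follows from Lemma 2.1 where $\varrho$ is small, and from the Lipschitz bound on $\varrho$ elsewhere. So trajectories starting at regular points near $(x,0)$ remain regular for a uniform time.

The map $H(z,t)=\exp(t\widetilde V)(z,0)$ is therefore defined and holomorphic on $B^\circ\times\mathbb D$. The backward flow gives its inverse. By Gronwall's inequality both maps have bounded differential. Since $X^\circ$ is geodesically convex, they extend to mutually inverse Lipschitz maps near $(x,0)$. They change $\varrho$ by a bounded factor, so they preserve the singular locus. ∎

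### 5.3. Proof of Theorem A

*The complex space.* Give $X\times\mathbb P^1$ the sheaf of continuous functions that are holomorphic on $\mathcal X^\circ$. Call this ringed space $\mathcal X$, and define $X_t$ similarly using $I_t$.

Consider the property that $X_t$ is a normal complex space with rational singularities and regular locus $X^\circ$. By Proposition 5.3 and compactness of $X$, for $t$ near $t_0$ every germ of $X_t$ is isomorphic to a germ of $X_{t_0}$, and conversely. So the property is locally constant in $t$. It holds for the original complex structure, and therefore for all $t$.

Proposition 5.3 now shows that $\mathcal X$ is a normal complex space, locally trivial over $\mathbb P^1$.

*The fibres are Kähler.* At the centre of the disc, the function $F$ satisfies $\bar\partial F_0=2\beta_1^{0,1}$. Hence the Kähler form of $I_{t_0}$ is $i\partial\bar\partial\operatorname{Im}F_0$, so it has continuous local potentials.

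Holomorphic functions on $X_{t_0}$ are locally bounded and harmonic, hence locally Lipschitz for $g$. These potentials are therefore strictly plurisubharmonic. By Varouchas's smoothing theorem [Va, Theorem 1], they define a Kähler class on $X_{t_0}$. By uniqueness, $g$ is the singular Ricci-flat metric in this class.

*The fibres are primitive symplectic.* We have $H^1(X_t,\mathcal O)=0$ because $b_1(X)=0$. Holomorphic 2-forms on $X_t^\circ$ are parallel [CGGN]. A unit quaternion identifies the spaces of parallel $(2,0)$-forms for any two of the complex structures. So each such space is one-dimensional.

*Periods.* The restriction $H^2(X,\mathbb R)\to H^2(X^\circ,\mathbb R)$ is injective. Indeed, a class $\alpha$ in its kernel pulls back to a combination of exceptional divisors on a resolution. Then $\int\alpha\,\beta^{2n-1}=0$ for all $\beta\in H^2(X,\mathbb R)$, and the Fujiki relation gives $\alpha=0$.

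We may thus compute periods on $X^\circ$. In the coordinate centred at the original complex structure,

$$[\sigma_t]=[\sigma]+2t[\omega]-t^2[\bar\sigma].$$

This parametrises the conic $\Omega_\Lambda\cap\mathbb P(W_{\mathbb C})$. ∎

## 6. Proof of Theorem B

With Theorem A available, we follow the strategy of Verbitsky and Huybrechts [Ve, Hu2].

View $\Omega_\Lambda$ as the space of oriented positive planes $\Pi\subset\Lambda_{\mathbb R}$. It is connected and simply connected. A positive 3-space $W$ defines the conic $C_W=\{\Pi\subset W\}$.

Call a positive subspace $W$ of dimension 2 or 3 *generic* if every rational polynomial on $\Lambda_{\mathbb R}$ invariant under $SO(W)$ is a polynomial in $q$. Here $SO(W)$ acts trivially on $W^\perp$.

**Step 1: generic subspaces are plentiful.** If $W$ is a generic 3-space, all but countably many $\Pi\in C_W$ are generic. This holds because the rotation groups of two distinct planes in $W$ generate $SO(W)$.

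For any $\Pi$, the generic spaces $W=\Pi\oplus\mathbb Rw$ are dense among the positive 3-spaces containing $\Pi$. To see this, let $p$ be a rational polynomial that is not a polynomial in $q$. The vectors $w\in\Pi^\perp$ such that $\Pi\wedge w\subset\mathfrak{so}(\Lambda_{\mathbb R})$ annihilates $p$ form a linear subspace. It is proper, because $\Pi\wedge\Pi^\perp$ generates $\mathfrak{so}(\Lambda_{\mathbb R})$. There are only countably many $p$.

**Step 2: at a generic period, the Kähler cone is the positive cone.** Let $S\subset X$ be an irreducible subvariety of dimension $k>0$. The rational polynomial $\alpha\mapsto\int_S\alpha^k$ is invariant under the Hodge circle $SO(\Pi)$, and it is positive at a Kähler class $\kappa$. So $k$ is even and the polynomial equals $c_Sq^{k/2}$ with $c_S>0$.

Let $\alpha$ lie in the component of $\{q>0\}\subset H^{1,1}(X,\mathbb R)$ containing $\kappa$. Expanding $q(s\alpha+t\kappa)^{k/2}$ gives

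$$\int_S\alpha^j\kappa^{k-j}>0\qquad\text{for all }S\text{ and }1\le j\le k .$$

Since the singularities are rational, $\alpha$ has a representative with smooth local potentials. The Demailly–Păun criterion for compact Kähler spaces [Vu, Corollary 3.8] says that a class with these two properties is Kähler.

**Step 3: generic conics lift.** Let $W$ be generic, and let $z\in\overline{\mathfrak M}$ lie over a point of $C_W$. Lift a small disc in $C_W$ through $z$. By Step 1, the lifted disc contains a marked variety $X'$ with generic period $\Pi'$.

By Step 2, a Kähler class of $X'$ spans $W\cap\Pi'^\perp$. Theorem A gives a section of $\overline P$ over all of $C_W$ through $X'$. Since $\overline{\mathfrak M}$ is Hausdorff, this section agrees with the lifted disc. So it passes through $z$.

**Step 4: $\overline P$ is a covering.** Take a smooth chart of $\Omega_\Lambda$ identified with a whole Euclidean space, and a point $z$ above it. Suppose the largest open ball $B$ about $\overline P(z)$ that carries a section $s$ through $z$ has finite radius.

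Let $\Pi\in\partial B$. The tangent spaces $\operatorname{Hom}(\Pi,\mathbb Rw)$ of the generic conics through $\Pi$ span $T_\Pi\Omega_\Lambda$. So one of these conics contains an arc in $B$ ending at $\Pi$. By Step 3, $s$ has a limit along this arc.

There is a section through that limit over a small ball $B_\Pi$ centred at $\Pi$. It agrees with $s$ on the convex set $B_\Pi\cap B$. If two such balls meet, their intersection is convex and meets $B$. The sections therefore glue and extend $s$ to a larger ball, a contradiction.

Thus every point above the chart lies on a section over the whole chart, and $\overline P$ is a covering. Its source is connected and its target is simply connected. So $\overline P$ is an isomorphism, which proves (1).

**Step 5: monodromy.** The monodromy group is the stabiliser of $\mathfrak M$ under the action of $O(\Lambda)$ on markings. As in [BL2], we use boundedness to show that the orbit of $\mathfrak M$ is finite.

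Choose $\Pi$ with $\Pi^\perp\cap\Lambda=\mathbb Zv$ and $q(v)>0$. By (1), every translate of $\mathfrak M$ has a point above $\Pi$. The corresponding varieties are projective [BL2, Theorem 1.2]. They are polarised by $\pm v$, with a degree fixed by the Fujiki relation.

By [FLTZ, Theorem 4.6], the stack of locally trivial families of polarised primitive symplectic varieties of fixed dimension and degree is smooth and of finite type. So these varieties occur in finitely many locally trivial polarised families over smooth algebraic bases.

The period maps of these families to arithmetic quotients are algebraic [Bo]. Their fibres over the class of $\Pi$ therefore have finitely many connected components. By local Torelli, the isomorphism class of the variety is constant on each component.

Hence only finitely many varieties occur. Each has finitely many markings with period $\Pi$, because the stabiliser of $\Pi$ in $O(\Lambda)$ preserves the positive 3-space $\Pi\oplus\mathbb Rv$ and so is finite. Therefore $\mathfrak M$ has finitely many translates, which proves (2). ∎
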